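\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{de}[lem]{Definition}
\newtheorem{tw}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{gtw}{Main Theorem}

\newcommand{\rems}{\noindent {\bf Remarks. }}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}

\begin{document}

\title{The action dimension of hyperbolic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a Gromov hyperbolic right-angled Coxeter group whose Davis complex has dimension
$n=\vcd W$. We show that the least dimension of a contractible manifold with a proper $W$-action
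is $2n-O(\log\log n)$. For actions by reflections we prove a similar lower bound without assuming
that $W$ is right-angled. These results are asymptotically sharp, non-cocompact counterparts of
the dimension bounds of Vinberg and of Januszkiewicz--\'Swi\k{a}tkowski.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

How closely can a Gromov hyperbolic Coxeter group of large dimension resemble a manifold?
Vinberg \cite{V} proved that $\mathbb H^n$ has no cocompact reflection groups for $n\geq 30$, and
Moussong \cite{M} conjectured that the virtual cohomological dimension of hyperbolic Coxeter groups
is bounded. The conjecture is false. Counterexamples were given by
Januszkiewicz--\'Swi\k{a}tkowski \cite{JS1,JS2} and Haglund \cite{H}, and a particularly simple
construction was found by Osajda \cite{O}. What survived of the conjecture is a statement about
manifolds: a hyperbolic Coxeter group that is a virtual Poincar\'e duality group has dimension at
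most $61$, and at most $4$ if it is right-angled \cite{JS1}.

The failure of a group $G$ to be a manifold group is measured by its \emph{action dimension}
$\actdim G$, the least dimension of a contractible manifold on which $G$ acts properly by
homeomorphisms; cf.\ \cite{BKK}. In these terms the theorem from \cite{JS1} gives
$\actdim W\geq \vcd W+1$ for hyperbolic Coxeter groups $W$ of large dimension. As far as we know, no
better general estimate has been obtained.

Here we show that the right estimate is $2\vcd W$, up to an error of doubly logarithmic size.
We work with groups whose virtual cohomological dimension equals the dimension of the Davis
complex. This holds, for example, whenever the nerve is a closed pseudomanifold, as in \cite{JS1}.
\medskip

The proof is an induction on $n=\vcd W$ (the notions used are explained in Section \ref{pre}).
Let a right-angled Coxeter group $W$ with nerve $L$ act properly on an acyclic $N$-manifold $X$.

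\vspace{0.4cm}
{\bf The basic induction.}
\medskip

\noindent
{\bf Step 1.} Pass to a minimal full subcomplex of $L$ carrying an $(n-1)$-cycle. If the fixed set
of some generator $v$ has codimension at least two, let the link of $v$ act on this fixed set. Then
$n$ drops by one and $N$ drops by at least two, so the induction applies.
\medskip

\noindent
{\bf Step 2.} Otherwise the fixed sets of the generators are separating hypersurfaces. They
bound a chamber with acyclic faces, and this forces the van Kampen class of $L$ to vanish in
degree $N$.
\medskip

\noindent
{\bf Step 3.} By the Gr\"unbaum--Kalai--Sarkaria inequality, some simplex of the cycle, of
dimension about $N/2$, has a link with at most $2n^2$ vertices. If $W$ is hyperbolic, such a link has
dimension $O(\log\log n)$.

\vspace{0.4cm}
This gives the lower bound in the following theorem. The upper bound is standard.

\begin{gtw}[cf.\ Theorem \ref{maint} and Corollary \ref{hyp}]
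Let $W$ be a Gromov hyperbolic right-angled Coxeter group whose Davis complex has dimension
$n=\vcd W\geq 2$. Then
$$
2n-2\log_2\log_2 n-14\;\leq\;\actdim W\;\leq\;2n .
$$
\end{gtw}

The lower bound applies to all topological actions. They need not be cocompact or locally
linear, and the generators need not act as reflections. If the nerve is $k$-large with $k>2n^2$, the
lower bound improves to $2n-4$. For actions by reflections we obtain the bound $2n-O(\log n)$ for
hyperbolic Coxeter groups that are not necessarily right-angled (Theorem \ref{general}). Thus a
hyperbolic reflection group of the kind considered here has, asymptotically, at most half the
dimension of the space it acts on.

Two limitations should be stated at once. We have not been able to remove the assumption on the
dimension of the Davis complex. Moreover, the proof uses torsion, and it says nothing about
torsion-free subgroups of finite index.
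\medskip

The idea of playing the average size of a link against negative curvature is due to Vinberg
\cite{V}, and it is also behind the bound in \cite{JS1}. There the average is controlled by
Nikulin's inequality, which needs the nerve to be a homology sphere. We replace that inequality by a
consequence of the Lefschetz theorem for simplicial spheres \cite{A,PP,KX}, which needs only an
embedding. The lower bound on the size of links is due to Constantinescu--Kahle--Varbaro
\cite{CKV}. The van Kampen obstruction was introduced into the study of action dimension by
Bestvina--Kapovich--Kleiner \cite{BKK}, and applied to right-angled Artin groups by
Avramidi--Davis--Okun--Schreve \cite{ADOS}. In those papers it is evaluated at infinity, whereas we
evaluate it on the fixed sets of finite subgroups. Induction on the codimension of fixed sets is a
familiar device of Smith theory; see e.g.\ Bridson--Vogtmann \cite{BV}.

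Section \ref{pre} collects definitions and the results that we quote. In Section \ref{cycles} we
relate van Kampen classes to face numbers and to acyclic covers. The basic induction is carried out
in Section \ref{proof}. Section \ref{ex} contains its applications and examples, and Section
\ref{nra} treats Coxeter groups that are not right-angled. We close with a variant and some open
questions in Section \ref{final}.

\section{Preliminaries}
\label{pre}

\subsection{Simplicial complexes}
\label{simpl}

Simplicial complexes are finite. We identify a simplex $\tau$ with its set of vertices, so that
$|\tau|=\dim\tau+1$, and we allow $\tau=\emptyset$. The link of $\tau$ in $L$ is denoted by
$L_\tau$, with $L_\emptyset=L$. The number of $i$-simplices is $f_i(L)$. For a vertex $v$, we write
$\St(v)$ for the set consisting of $v$ and its neighbours. A flag complex is \emph{$k$-large} if no
full subcomplex is a cycle of length less than $k$. This property passes to links and to full
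subcomplexes.

Let $\dim L=n-1$ and $|\tau|<n$. A \emph{top cycle} in $L_\tau$ is a nonzero reduced simplicial
cycle of dimension $n-1-|\tau|$, with coefficients in some field. Its \emph{support} is the
subcomplex generated by the simplices with nonzero coefficients, and its \emph{vertices} are those
of the support. Let $z$ be a top cycle in $L_\tau$ and let $\varphi$ be a non-maximal simplex of its
support. Keeping the terms of $z$ that contain $\varphi$ and deleting $\varphi$ from them, with the
usual signs, gives a top cycle $z_\varphi$ in $L_{\tau\cup\varphi}$.

\begin{tw}[{\cite[Theorem 4.2]{CKV}}]
\label{ckv}
A $5$-large complex of dimension $d$ that has a top cycle has more than $(25/12)^{2^{d-3}}$ vertices.
\end{tw}

\subsection{Coxeter groups}
\label{cox}

Our reference is \cite{D}. The \emph{nerve} $L$ of a Coxeter system $(W,S)$ has vertex set $S$. Its
simplices are the \emph{spherical} subsets, that is, the sets $T\subseteq S$ generating a finite
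subgroup $W_T$. The Davis complex has dimension $\dim L+1$. A right-angled Coxeter group is determined
by its nerve, which can be any flag complex, and it is Gromov hyperbolic iff the nerve is
$5$-large \cite{M}.

Let $\dim L=n-1$. By \cite[Corollary 8.5.5]{D} we have $\vcd W=n$ iff
$\overline H^{n-1}(L-\sigma;\Z)\neq 0$ for some simplex $\sigma$, possibly empty. Top-dimensional
cohomology of $L$ surjects onto that of any subcomplex. Hence
\begin{equation}
\label{thin}
\vcd W=\dim L+1\quad\text{iff}\quad L\text{ has a top cycle.}
\end{equation}

\subsection{Cohomology manifolds}
\label{cm}

Fixed sets of topological involutions need not be manifolds, so we work with separable metrizable,
locally compact $\F_2$-cohomology manifolds without boundary. Cohomology of spaces is sheaf
cohomology, with coefficients in $\F_2$ unless others are indicated. We use the following standard
facts; see \cite[Section V.16]{Br}.

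Open subsets and products of cohomology manifolds are cohomology manifolds. A cohomology
$m$-manifold $Y$ has cohomological dimension $m$, and $H^{m-i}(Y)$ is the dual of $H^i_c(Y)$. If $Y$ is
connected, then $H^m_c(Y)=\F_2$, and $H^m_c(A)=0$ for every proper closed subset $A$.

By an \emph{acyclic $m$-manifold} we mean a cohomology $m$-manifold with the cohomology of a point.
Equivalently, $H^*_c$ is $\F_2$ in degree $m$ and zero elsewhere. By the K\"unneth formula for $H^*_c$,
a product of acyclic manifolds is an acyclic manifold.

\begin{tw}[Smith; see {\cite[Sections II.19 and V.16]{Br}}]
\label{smith}
If $(\Z/2)^r$ acts on an acyclic manifold, then the fixed set is an acyclic manifold. In particular
it is nonempty and connected.
\end{tw}

\begin{lem}[Cutting]
\label{cut}
Let $Y$ be an acyclic $m$-manifold and let $Z\subsetneq Y$ be a closed subset that is an acyclic
$k$-manifold. Then $k<m$, and $Z$ has empty interior. If $k\leq m-2$ then $Y\setminus Z$ is connected.
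If $k=m-1$ then $Y\setminus Z$ has exactly two components, and both are acyclic $m$-manifolds.
\end{lem}
\begin{proof}
We have $H^k_c(Z)\neq0$, whereas $H^i_c(Z)=0$ for $i\geq m$. So $k<m$, and $Z$ contains no nonempty open
subset of $Y$ by dimension. The remaining claims are read off the exact sequence
$$
H^{i-1}_c(Y)\to H^{i-1}_c(Z)\to H^i_c(Y\setminus Z)\to H^i_c(Y)\to H^i_c(Z),
$$
since $\dim H^m_c(Y\setminus Z)$ is the number of components of $Y\setminus Z$.
\end{proof}

\subsection{Embeddings of complexes}
\label{emb}

For a space $Y$ with a free involution, let $\overline Y$ be the quotient and let
$w(Y)\in H^1(\overline Y)$ be the class of the double cover. The \emph{deleted product} $D(L)$ of a
complex $L$ is the union of the cells $\tau\times\tau'$, over all pairs of disjoint nonempty simplices.
Exchanging the factors is a free involution of $D(L)$. We abbreviate $w(D(L))$ to $w_L$, and we call
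$w_L^N$ the \emph{van Kampen class of degree $N$}.

We need three results. In the first, $\beta\colon H^{*}(\,\cdot\,;\F_2)\to H^{*+1}(\,\cdot\,;\Z)$ is the
Bockstein homomorphism. The class $\beta(w_K^{2j-1})$ is the pullback of the generator of
$H^{2j}(\R P^\infty;\Z)$, so it is the integral van Kampen obstruction of $K$; see \cite{Me}.

\begin{tw}[van Kampen, Shapiro, Wu; see \cite{FKT,Me}]
\label{vk}
Let $K$ be a complex of dimension $j\geq3$. If $\beta(w_K^{2j-1})=0$, then $K$ has a PL embedding in
$\R^{2j}$.
\end{tw}

\begin{tw}[\cite{AP}]
\label{fary}
If a complex $K$ has a PL embedding in a PL manifold, then some triangulation of this manifold
contains $K$ as a subcomplex.
\end{tw}

\begin{tw}[\cite{PP,KX}]
\label{lef}
Let $\Delta$ be a triangulated $2j$-sphere. There are a field $\K$ of characteristic $2$ and linear forms
$\theta_1,\dots,\theta_{2j+1},\ell$ in the Stanley--Reisner ring $\K[\Delta]$ such that, for
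$A=\K[\Delta]/(\theta_1,\dots,\theta_{2j+1})$, multiplication by $\ell$ maps $A_j$ onto $A_{j+1}$.
\end{tw}

\section{Van Kampen classes of cycles}
\label{cycles}

In this section we give one criterion for the non-vanishing of van Kampen classes and one for their
vanishing. We begin with a weak form of the Gr\"unbaum--Kalai--Sarkaria inequality \cite{A}. It is not
new, but we include the deduction because our hypothesis is a cohomological one.

\begin{lem}[Face numbers]
\label{gks}
Let $K$ be a complex of dimension $j\geq 3$ with $w_K^{2j-1}=0$. Then
$f_j(K)\leq(2j+2)f_{j-1}(K)$.
\end{lem}
\begin{proof}
By Theorems \ref{vk} and \ref{fary}, $K$ is a subcomplex of a triangulated $2j$-sphere $\Delta$. By
Theorem \ref{lef}, the space $\K[\Delta]_{j+1}$ is the sum of the images of $\K[\Delta]_j$ under
multiplication by $2j+2$ linear forms. The same is then true in every graded quotient of $\K[\Delta]$.
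Take the quotient $R$ of $\K[K]$ by the squares of all the variables. Then $\dim R_{j+1}=f_j(K)$ and
$\dim R_j=f_{j-1}(K)$.
\end{proof}

\begin{de}[Branching]
\label{branch}
Let $c\geq1$ be an integer. A complex $L$ of dimension $n-1$ is \emph{$c$-branched} if, for every
simplex $\tau$ with $|\tau|<n-c$, every top cycle in $L_\tau$ has more than $2n^2$ vertices.
\end{de}

If $L$ is $c$-branched, then so are its subcomplexes of dimension $n-1$ and its vertex links of
dimension $n-2$.

\begin{prop}[Non-vanishing]
\label{nonvan}
Let $L$ be a $c$-branched complex of dimension $n-1$ that has a top cycle. If $N\geq n$ and $w_L^N=0$,
then $N\geq 2n-2c-2$.
\end{prop}
\begin{proof}
If $N\leq3$ then $2n-4\leq n\leq N$. So let $N\geq4$ and put $j=\lfloor N/2\rfloor+1$. Then $j\geq3$ and
$2j-2\leq N\leq 2j-1$. It suffices to show that $j\geq n-c$.

Suppose that $j<n-c$. Let $K$ be the $j$-skeleton of the support of a top cycle $z$ in $L$. Since
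$D(K)\subseteq D(L)$, we have $w_K^{2j-1}=0$. Let $\tau$ be a $(j-1)$-simplex of $K$. The $j$-simplices of $K$
containing $\tau$ correspond to the vertices of $z_\tau$, and there are more than $2n^2$ of these.
Together with Lemma \ref{gks} this gives
$$
2n^2f_{j-1}(K)<(j+1)f_j(K)\leq 2(j+1)^2f_{j-1}(K),
$$
which is impossible because $j+1\leq n$.
\end{proof}

The vanishing criterion says that a ``homological embedding'' in an acyclic manifold is as good as
an embedding in $\R^N$.

\begin{prop}[Vanishing]
\label{van}
Let $F$ be a subspace of an acyclic $N$-manifold $X$, where $N\geq 1$. Suppose that open subsets
$B_\tau$ of $F$ are given for the simplices $\tau$ of a complex $L$, such that
\begin{enumerate}
\item $B_\emptyset=\emptyset$ and $B_\tau\cap B_{\tau'}=B_{\tau\cap\tau'}$;
\item $B_\tau\times B_{\tau'}$ has the cohomology of a point whenever $\tau$ and $\tau'$ are nonempty.
\end{enumerate}
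Then $w_L^N=0$.
\end{prop}
\begin{proof}
Let $E$ be the complement of the diagonal in $X\times X$. The exact sequence of the pair shows that
$H^*_c(E)$ is concentrated in degrees $N+1$ and $2N$. By duality, $H^i(E)=0$ for $i\geq N$. By the Gysin
sequence, multiplication by $w(E)$ is injective on $H^i(\overline E)$ for $i\geq N$. These groups vanish
for $i>2N$, so they vanish for $i\geq N$. In particular $w(E)^N=0$.

Let $P$ be the poset of ordered pairs of disjoint nonempty simplices of $L$. Its realization $|P|$ is the
barycentric subdivision of $D(L)$. For $p=(\tau,\tau')\in P$, put $U_p=B_\tau\times B_{\tau'}$, and let
$\st(p)$ be the open star of $p$ in $|P|$. By (1) we have $U_p\subseteq E$, and $U_p\subseteq U_q$ for $p\leq q$.
Consider the space
$$
Y=\bigcup_{p\in P}U_p\times\st(p)\;\subseteq\;E\times|P|
$$
with the diagonal involution. Both projections are equivariant, and the first shows that $w(Y)^N=0$.

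The sets $U_p\times\st(p)$ form an open cover of $Y$. A family of them has empty intersection unless the
indices form a chain $p_0<\dots<p_k$. In that case the intersection is $U_{p_0}\times\bigcap_i\st(p_i)$, which
has the cohomology of a point by (2). Thus the projection $Y\to|P|$ takes an acyclic open cover into the
acyclic open cover $\{\st(p)\}$, and it induces an isomorphism of their nerves. By Leray's theorem it is
an isomorphism on cohomology. By the spectral sequences of the double covers, so is the induced map
of quotients. This map pulls $w_L^N$ back to $w(Y)^N=0$.
\end{proof}

\section{The basic induction}
\label{proof}

We now carry out the three steps from the Introduction. Hyperbolicity enters only through branching,
so we do not assume it in this section.

Fix $c\geq1$. Let $L$ be a $c$-branched flag complex of dimension $n-1$ that has a top cycle, and let
$(W,S)$ be the right-angled Coxeter system with nerve $L$. Suppose that $W$ acts on an acyclic $N$-manifold
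$X$ with finite point stabilizers. We prove by induction on $n$ that
\begin{equation}
\label{goal}
N\geq 2n-2c-2 .
\end{equation}
For $n=1$ the right-hand side is negative, so let $n\geq2$.
\medskip

\noindent
{\bf Step 1.}
Replacing $W$ by a special subgroup, we may assume that no proper full subcomplex of $L$ carries a nonzero
$(n-1)$-cycle. Fix a top cycle $z$ in $L$. Every vertex of $L$ is then a vertex of $z$. Hence each link $L_v$
has dimension $n-2$ and contains the top cycle $z_v$.

\begin{lem}[Minimal nerves]
\label{min}
Let $v$ be a vertex of $L$.
\begin{enumerate}
\item If $u\neq v$ then $\St(v)\not\subseteq\St(u)$.
\item The full subcomplex spanned by $S\setminus\St(v)$ is nonempty and connected.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise $L_v$ is a cone with apex $u$, and a cone has no top cycle.

(2) The set is nonempty because $L$ is not a cone. Suppose it splits into nonempty sets $A$ and $A'$ with
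no edge between them. Then $L$ is the union of the full subcomplexes spanned by $A\cup\St(v)$ and by
$A'\cup\St(v)$, and their intersection is a cone. By the Mayer--Vietoris sequence one of the two has nonzero
homology in degree $n-1$. This contradicts minimality.
\end{proof}

For a simplex $\sigma$, let $F_\sigma\subseteq X$ be the fixed set of $W_\sigma$; we write $F_v$ for $F_{\{v\}}$.
By Theorem \ref{smith} each $F_\sigma$ is an acyclic manifold. The special subgroup with nerve $L_v$ commutes
with $v$, so it acts on $F_v$, again with finite stabilizers. If $\dim F_v\leq N-2$ for some $v$, the inductive
hypothesis gives $N-2\geq2(n-1)-2c-2$, which is \eqref{goal}.
\medskip

\noindent
{\bf Step 2.}
From now on we assume that $\dim F_v\geq N-1$ for every $v\in S$. Two non-adjacent vertices generate an
infinite group, and stabilizers are finite. Therefore
\begin{equation}
\label{meet}
F_u\cap F_v\neq\emptyset\quad\text{iff}\quad u\in\St(v).
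\end{equation}
In particular, $F_v\subseteq F_u$ implies $\St(v)\subseteq\St(u)$. By Lemma \ref{min}(1),
\begin{equation}
\label{noincl}
F_v\not\subseteq F_u\quad\text{for } u\neq v .
\end{equation}
So no $F_u$ is equal to $X$. By Lemma \ref{cut}, each $F_u$ has dimension $N-1$, and $X\setminus F_u$ consists of
two acyclic $N$-manifolds. We call them the \emph{sides} of $F_u$.

\begin{lem}[Sides]
\label{sides}
Let $u\in S$.
\begin{enumerate}
\item The involution $u$ exchanges the sides of $F_u$.
\item Every neighbour of $u$ preserves each side of $F_u$.
\item One side of $F_u$ contains $F_v$ for all $v\notin\St(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A side preserved by $u$ would contain a fixed point of $u$, by Theorem \ref{smith}.

(2) A neighbour $v$ commutes with $u$, so it preserves $F_u$. If it exchanged the sides, we would have
$F_v\subseteq F_u$, contrary to \eqref{noincl}.

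(3) By \eqref{meet} and Lemma \ref{min}(2), the union of these sets is connected and is disjoint from $F_u$.
\end{proof}

Let $H_u$ be the side described in (3). For a simplex $\sigma$ and a set $U\subseteq S\setminus\sigma$, put
$$
R(\sigma,U)=F_\sigma\cap\bigcap_{u\in U}H_u .
$$

\begin{lem}[Faces of the chamber]
\label{faces}
Each set $R(\sigma,U)$ is an acyclic manifold of dimension $N-|\sigma|$. In particular $N\geq n$.
\end{lem}
\begin{proof}
We use induction on $|U|$, for all $\sigma$ at once.

For $U=\emptyset$ we only have to compute the dimension of $F_\sigma$. Let $u\notin\sigma$ be such that
$\sigma\cup\{u\}$ is a simplex. By Lemma \ref{sides}(2), the group $W_\sigma$ acts on each side of $F_u$. By Theorem
\ref{smith} it has a fixed point in each of them. So $F_{\sigma\cup\{u\}}$ separates $F_\sigma$, and by Lemma \ref{cut}
it has codimension one in $F_\sigma$. Since $F_\emptyset=X$, we get $\dim F_\sigma=N-|\sigma|$.

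Now let $R=R(\sigma,U)$ and $u\notin\sigma\cup U$. We prove the claim for $R\cap H_u$. Suppose first that
$\sigma\cup\{u\}$ is not a simplex. As $L$ is flag, some $v\in\sigma$ lies outside $\St(u)$. Then
$R\subseteq F_v\subseteq H_u$, and there is nothing to prove.

Suppose that $\sigma\cup\{u\}$ is a simplex. By the inductive hypothesis,
$Z=R\cap F_u=R(\sigma\cup\{u\},U)$ is an acyclic manifold of codimension one in $R$. By Lemma \ref{cut},
$R\setminus Z$ has two components, both acyclic manifolds. Each lies in a side of $F_u$, and it remains to see
that they lie in different sides. The set $R$ is open in $F_\sigma$, and $u$ preserves $F_\sigma$. Hence
$R\cap uR$ is a $u$-invariant open subset of $R$ containing $Z$. Since $Z$ is nonempty and has empty interior
in $R$, this subset contains a point $x\notin Z$. By Lemma \ref{sides}(1), the points $x$ and $ux$ of
$R\setminus Z$ lie in different sides.
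\end{proof}

Let $F=\bigcup_{v\in S}F_v$. For a simplex $\tau$ put
$$
B_\tau=F\cap\bigcap_{u\notin\tau}H_u=\bigcup_{v\in\tau}R(\{v\},S\setminus\tau).
$$
These sets are open in $F$, and they satisfy condition (1) of Proposition \ref{van}. Let $\tau,\tau'$ be
nonempty. The product $B_\tau\times B_{\tau'}$ is covered by its closed subsets
$R(\{v\},S\setminus\tau)\times R(\{v'\},S\setminus\tau')$, where $v\in\tau$ and $v'\in\tau'$. Every intersection of members
of this cover has the form
$$
R(\sigma,S\setminus\tau)\times R(\sigma',S\setminus\tau'),\qquad \sigma\subseteq\tau,\quad\sigma'\subseteq\tau',
$$
and so it is an acyclic manifold by Lemma \ref{faces}. Condition (2) now follows from the Mayer--Vietoris
sequence. We conclude that $w_L^N=0$.
\medskip

\noindent
{\bf Step 3.}
The complex $L$ is $c$-branched and has a top cycle. By Step 2 we have $N\geq n$ and $w_L^N=0$. So
Proposition \ref{nonvan} gives \eqref{goal}, and the induction is complete. We have proved the following.

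\begin{tw}
\label{maint}
Let $L$ be a $c$-branched flag complex of dimension $n-1$ that has a top cycle. If the right-angled Coxeter
group with nerve $L$ acts with finite point stabilizers on an acyclic $N$-manifold, then $N\geq2n-2c-2$.
\end{tw}

\section{Hyperbolic right-angled Coxeter groups}
\label{ex}

We first recall the standard upper bound; cf.\ \cite{ADOS}.

\begin{prop}[Upper bound]
\label{upper}
A right-angled Coxeter group $W$ whose nerve $L$ has dimension $n-1$ acts properly, by reflections, on a
contractible $2n$-manifold.
\end{prop}
\begin{proof}
By general position and Theorem \ref{fary}, $L$ is a subcomplex of a PL triangulation of the
$(2n-1)$-sphere. Perform stellar subdivisions at all simplices not in $L$, in order of decreasing
dimension. Since $L$ is flag, the result is a flag sphere containing $L$ as a full subcomplex. The Davis
complex of the corresponding right-angled Coxeter group is a contractible $2n$-manifold, and $W$ is a
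special subgroup of that group.
\end{proof}

\begin{cor}[Hyperbolic groups]
\label{hyp}
Let $W$ be a Gromov hyperbolic right-angled Coxeter group whose Davis complex has dimension
$n=\vcd W\geq2$. Then
$$
2n-2\log_2\log_2n-14\leq\actdim W\leq2n .
$$
If the nerve is $k$-large for some $k>2n^2$, then $\actdim W\geq2n-4$.
\end{cor}
\begin{proof}
The nerve $L$ is $5$-large, and by \eqref{thin} it has a top cycle. Put $c=3+\lceil\log_2\log_2(2n^2)\rceil$.
If $|\tau|<n-c$, the vertices of a top cycle in $L_\tau$ span a $5$-large complex of dimension
$n-1-|\tau|\geq c$. By Theorem \ref{ckv} there are more than $2^{2^{c-3}}\geq2n^2$ of them. So $L$ is
$c$-branched. Since $\log_2(2n^2)\leq4\log_2n$, we have $c\leq6+\log_2\log_2n$. The first assertion follows
from Theorem \ref{maint} and Proposition \ref{upper}.

Now let $L$ be $k$-large with $k>2n^2$, and let $y$ be a top cycle in $L_\tau$, where $|\tau|\leq n-2$. Choose a
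simplex $\varphi$ of its support with $|\tau\cup\varphi|=n-2$. Then $y_\varphi$ is a nonzero $1$-cycle in a graph of
girth at least $k$, so $y$ has at least $k$ vertices. Thus $L$ is $1$-branched, and Theorem \ref{maint} applies.
\end{proof}

\noindent
{\bf Examples.} For all $n\geq 2$ and $k\geq5$ there are finite $k$-large closed pseudomanifolds of dimension
$n-1$; see \cite{JS1,JS2}. Their fundamental classes mod $2$ are top cycles. So Corollary \ref{hyp} applies
in every dimension, and by Proposition \ref{upper} the coefficient $2$ in it cannot be increased. For
$k>2n^2$ it places the action dimension of these groups between $2n-4$ and $2n$.
\medskip

\rems
1) The lower bounds hold for every group containing such a $W$, since a proper action restricts to a
proper action of any subgroup.

2) The nerves constructed in \cite{O} are thickenings of cubical complexes, and they do not in general
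satisfy \eqref{thin}. The corresponding groups have large action dimension for a cruder reason. The
thickening of an $m$-dimensional cubical complex has a simplex with $2^m$ vertices. If the nerve is not a
cone, the group has no nontrivial finite normal subgroup, so all its proper actions are effective. An
effective action of $(\Z/2)^{2^m}$ on an acyclic manifold needs dimension at least $2^m$; see
\cite[Section 4]{BV}.

\section{Reflection groups that are not right-angled}
\label{nra}

This section deals with arbitrary hyperbolic Coxeter systems, but only with actions by reflections. We say
that $(W,S)$ \emph{acts as a reflection group} on a smooth manifold $X$ if the action is smooth and proper,
and has a strict fundamental domain $C$ that is a manifold with corners, whose facets are the fixed sets
$C_s=C\cap X^s$, $s\in S$; cf.\ \cite[Section 10.1]{D}. This covers finitely generated discrete reflection groups
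in $\mathbb H^N$ and Vinberg's linear reflection groups acting on the interiors of their Tits cones.

We need a substitute for Theorem \ref{ckv}. In this section two generators are called \emph{linked} if they
do not commute, that is, if they are joined in the Coxeter diagram. A \emph{circuit} is a minimal non-spherical
subset of $S$. We use three facts, in which $W$ is hyperbolic.
\begin{itemize}
\item[(a)] An element of a spherical set is linked to at most three others in that set. This follows from the
classification of finite Coxeter groups.
\item[(b)] A circuit has a connected diagram and at most five elements. Indeed, by Lann\'er's classification
\cite[Section 6.9]{D} a larger circuit generates a Euclidean reflection group, which contains $\Z^2$.
\item[(c)] The union of two circuits has a connected diagram. Otherwise $W$ would contain the direct product
of two infinite Coxeter groups.
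\end{itemize}

\begin{lem}[Size of cycles]
\label{size}
Let $L$ be the nerve of a hyperbolic Coxeter system, with $\dim L=n-1$. Let $y$ be a top cycle in $L_\tau$
with $p$ vertices, and put $d=n-|\tau|$. Then $d\leq25+4\cdot10^4\ln p$.
\end{lem}
\begin{proof}
We use induction on $d$, and may assume $d>25$. Let $V$ be the set of vertices of $y$.

Let $\sigma$ be a maximal simplex of the support of $y$, so that $|\sigma|=d$. Since $y$ is a cycle, for each
$v\in\sigma$ there is $v'\in V\setminus\sigma$ such that $\tau\cup(\sigma\setminus\{v\})\cup\{v'\}$ is spherical. For
$u\in V\setminus\sigma$, the set $\tau\cup\sigma\cup\{u\}$ has $n+1$ elements, so it contains a circuit. This circuit
contains $u$ and every $v$ with $v'=u$. By (b) there are at most four such $v$. Hence $p\geq5d/4$.

Choose a maximal family of circuits $M_1,\dots,M_q\subseteq\tau\cup V$ such that the sets $M_i\cap V$ are pairwise
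disjoint. By maximality $\tau\cup(V\setminus\bigcup_iM_i)$ is spherical, so $p-5q\leq d$. Therefore $q\geq p/25$, and in
particular $q\geq2$.

The set $\tau\cup\{x\}$ is spherical for each $x\in\tau\cup V$. So by (a), each such $x$ is linked to at most three
elements of $\tau$. For the same reason each $M_i$ has at least two elements in $V$, and hence at most three in
$\tau$. Let $Q$ consist of the elements of $M_1$ and of the endpoints of all paths in the diagram that start in
$M_1$, have length at most three, and have all their other vertices in $\tau$. Then
$|Q|\leq5(1+3+9+27)=200$.

For $i\geq2$, use (c) to choose a shortest path in $M_1\cup M_i$ from $M_1$ to $M_i\cap V$. It has positive length,
and its interior vertices lie in $M_i\cap\tau$. So some element of $M_i\cap V$ is linked to an element of $Q$. It
follows that some $u\in Q$ is linked to at least $(q-1)/200\geq10^{-4}p$ elements of $V$.

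Start with the simplex $\{u\}$ if $u\in V$, and with the empty simplex if $u\in\tau$. Add elements of $V$ linked to
$u$ for as long as the result stays in the support of $y$. By (a) we end with a simplex $\varphi$ satisfying
$1\leq|\varphi|\leq4$. No vertex of $y_\varphi$ is linked to $u$, so $y_\varphi$ has at most $(1-10^{-4})p$ vertices. By
induction,
$$
d-4\leq d-|\varphi|\leq25+4\cdot10^4\,(\ln p-10^{-4}),
$$
which is the required inequality.
\end{proof}

\begin{tw}[Reflection groups]
\label{general}
There is an absolute constant $\kappa$ with the following property. Let $(W,S)$ be a Gromov hyperbolic Coxeter
system whose Davis complex has dimension $n=\vcd W\geq2$. If $(W,S)$ acts as a reflection group on a
contractible $N$-manifold $X$, then $N\geq2n-\kappa\ln n$.
\end{tw}
\begin{proof}
By \eqref{thin} the nerve $L$ has a top cycle. By Lemma \ref{size} it is $c$-branched for
$c=\lfloor25+4\cdot10^4\ln(2n^2)\rfloor$.

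Since $X$ is contractible, the face $C_\sigma=\bigcap_{s\in\sigma}C_s$ is acyclic for each nonempty simplex $\sigma$ of
$L$; see \cite[Section 8.2]{D}. It is a manifold with corners of dimension $N-|\sigma|$, so $N\geq n$. Put
$$
F=\bigcup_{s\in S}C_s,\qquad B_\tau=F\setminus\bigcup_{u\notin\tau}C_u .
$$
The sets $B_\tau$ are open in $F$ and satisfy condition (1) of Proposition \ref{van}. For
$\emptyset\neq\sigma\subseteq\tau$, the set $C_\sigma\cap B_\tau$ is obtained from $C_\sigma$ by deleting a closed part of its
boundary, so it is acyclic. By the Mayer--Vietoris sequence $B_\tau$ is acyclic for $\tau\neq\emptyset$. These sets are
polyhedra, so their products are acyclic as well. Thus $w_L^N=0$ by Proposition \ref{van}, and
$N\geq2n-2c-2$ by Proposition \ref{nonvan}.
\end{proof}

\section{Final remarks}
\label{final}

\subsection{Groups with small flats}
\label{flats}

Theorem \ref{maint} also applies to groups that are not hyperbolic, as long as their free abelian subgroups
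have small rank.

\begin{prop}
Let $W$ be a right-angled Coxeter group whose Davis complex has dimension $n=\vcd W\geq 2$. If $W$ does not
contain $\Z^{r+1}$, then
$$
\actdim W\geq2n-32r\ln n-4 .
$$
\end{prop}
\begin{proof}
Let $y$ be a top cycle in $L_\tau$ with $p$ vertices, and put $d=n-|\tau|$. Since $L$ is flag, the vertices $v'$ in the
proof of Lemma \ref{size} are distinct, so $p\geq2d$. Take a maximal family of disjoint non-adjacent pairs of
vertices of $y$. It misses at most $d$ vertices, so it has at least $p/4$ members.

Let $\delta$ be the largest number of non-neighbours that a vertex of $y$ has among the vertices of $y$. A greedy
choice gives at least $p/(8\delta)$ pairs of the family that span a join. They generate a direct product of
infinite dihedral groups, so $\delta\geq p/(8r)$. Thus, if $d\geq2$, some $y_v$ has at most $(1-1/(8r))p$ vertices.
By induction $p\geq2e^{(d-1)/(8r)}$. Hence $L$ is $c$-branched for $c=\lfloor16r\ln n\rfloor+1$, and Theorem
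\ref{maint} applies.
\end{proof}

\subsection{Open questions}
\label{open}

We do not know whether the error term in the Main Theorem can be replaced by a constant. It comes from
comparing Theorem \ref{ckv} with the factor $2j+2$ in Lemma \ref{gks}.

We also do not know whether $\actdim W\geq(2-o(1))\vcd W$ holds for all hyperbolic right-angled Coxeter groups.
The difficulty is in Step 3. A cycle that is not of top dimension can have small links, because its links may
bound in the links of the nerve.

Finally, it would be interesting to prove the lower bound for torsion-free subgroups of finite index in the
groups of the Main Theorem. A related question is whether the Gromov boundary of such a group can embed in a
sphere of dimension $(2-\varepsilon)n$, for a fixed $\varepsilon>0$ and arbitrarily large $n$.

\begin{thebibliography}{ADOS}

\bibitem[A]{A} K. Adiprasito, \emph{Combinatorial Lefschetz theorems beyond positivity}, arXiv:1812.10454.

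\bibitem[AP]{AP} K. Adiprasito and Z. Pat\'akov\'a, \emph{A higher-dimensional version of F\'ary's theorem},
arXiv:2404.12265.

\bibitem[ADOS]{ADOS} G. Avramidi, M. W. Davis, B. Okun and K. Schreve, \emph{The action dimension of
right-angled Artin groups}, Bull. Lond. Math. Soc. \textbf{48} (2016), 115--126.

\bibitem[BKK]{BKK} M. Bestvina, M. Kapovich and B. Kleiner, \emph{Van Kampen's embedding obstruction for
discrete groups}, Invent. Math. \textbf{150} (2002), 219--235.

\bibitem[Br]{Br} G. E. Bredon, \emph{Sheaf theory}, second edition, Graduate Texts in Mathematics 170,
Springer, 1997.

\bibitem[BV]{BV} M. R. Bridson and K. Vogtmann, \emph{Actions of automorphism groups of free groups on homology
spheres and acyclic manifolds}, Comment. Math. Helv. \textbf{86} (2011), 73--90.

\bibitem[CKV]{CKV} A. Constantinescu, T. Kahle and M. Varbaro, \emph{Linear syzygies, hyperbolic Coxeter groups
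and regularity}, Compos. Math. \textbf{155} (2019), 1076--1097.

\bibitem[D]{D} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[FKT]{FKT} M. H. Freedman, V. S. Krushkal and P. Teichner, \emph{Van Kampen's embedding obstruction is
incomplete for $2$-complexes in $\R^4$}, Math. Res. Lett. \textbf{1} (1994), 167--176.

\bibitem[H]{H} F. Haglund, \emph{Complexes simpliciaux hyperboliques de grande dimension}, preprint, Orsay, 2003.

\bibitem[JS1]{JS1} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension},
Comment. Math. Helv. \textbf{78} (2003), 555--583.

\bibitem[JS2]{JS2} T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{104} (2006), 1--85.

\bibitem[KX]{KX} K. Karu and E. Xiao, \emph{On the anisotropy theorem of Papadakis and Petrotou}, Algebr. Comb.
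\textbf{6} (2023), 1313--1330.

\bibitem[Me]{Me} S. A. Melikhov, \emph{The van Kampen obstruction and its relatives}, Proc. Steklov Inst. Math.
\textbf{266} (2009), 142--176.

\bibitem[M]{M} G. Moussong, \emph{Hyperbolic Coxeter groups}, Ph.D. thesis, The Ohio State University, 1988.

\bibitem[O]{O} D. Osajda, \emph{A construction of hyperbolic Coxeter groups}, Comment. Math. Helv. \textbf{88}
(2013), 353--367.

\bibitem[PP]{PP} S. A. Papadakis and V. Petrotou, \emph{The characteristic $2$ anisotropicity of simplicial
spheres}, arXiv:2012.09815.

\bibitem[V]{V} \`E. B. Vinberg, \emph{Absence of crystallographic groups of reflections in Lobachevskii spaces of
large dimension}, Trudy Moskov. Mat. Obshch. \textbf{47} (1984), 68--102.

\end{thebibliography}

\end{document}
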